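\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\al{\alpha}
\def\e{\varepsilon}
\def\D{\Delta}
\def\od{\overline{\dim}}
\def\ud{\underline{\dim}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}


\title[Dimensions of invariant measures in the analytic class]
{Dimensions of invariant measures for analytic circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every Liouville number $\tau$ and every $0\le\beta\le1$, Sadovskaya
constructed a $C^\infty$ circle diffeomorphism with rotation number $\tau$
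whose invariant measure has lower pointwise and box dimensions $\beta$ and
upper ones equal to $1$. We find all pairs $(\tau,\beta)$ for which the
diffeomorphism can be real-analytic. For $0<\beta<1$ this happens exactly
when $\tau$ is outside an explicit class $\cH^*$, which lies strictly
between Yoccoz's class $\cH$ and the Brjuno numbers. For $\tau\in\cH^*$ we
prove a dichotomy: an analytic diffeomorphism is either analytically
conjugate to the rotation, or its invariant measure has Hausdorff and lower
box dimensions zero.
\end{abstract}

\maketitle

\section{Introduction}

A $C^2$ circle diffeomorphism with irrational rotation number is
topologically conjugate to a rotation and preserves a unique probability
measure. The conjugacy is the distribution function of this measure, so the
dimensions of the measure quantify how singular the conjugacy is. In this
paper we study these dimensions for real-analytic diffeomorphisms.

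The {\em lower and upper pointwise dimensions} of a measure $\mu$ at $x$ are
$$
 \underline d_\mu(x)=\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r},
 \qquad
 \overline d_\mu(x)=\limsup_{r\to0}\frac{\log\mu(B(x,r))}{\log r}.
$$
The Hausdorff and box dimensions of $\mu$ are recalled in
Section~\ref{dims}.

For a $C^\infty$ diffeomorphism with Diophantine rotation number the
conjugacy is smooth \cite{H,Y1}, and all dimensions equal $1$. Kalinin and
Sadovskaya \cite{KS} gave smooth examples in which the lower and upper
dimensions differ. Sadovskaya \cite{S} then proved that for every Liouville
number $\tau$ and every $0\le\beta\le1$ there is a $C^\infty$ diffeomorphism
with rotation number $\tau$ whose invariant measure satisfies
\begin{equation}\label{goal}
\begin{aligned}
 &\underline d_\mu(x)=\beta\ \text{ and }\ \overline d_\mu(x)=1
   \quad\text{for $\mu$-almost every }x,\\
 &\dim_H\mu=\ud_B\,\mu=\beta\ \text{ and }\ \od_B\,\mu=1.
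\end{aligned}
\end{equation}
Matsumoto \cite{M} showed that Hausdorff dimension zero is generic among
smooth diffeomorphisms with a given Liouville rotation number. These
constructions use approximation by conjugation and do not give analytic
maps. Analytic examples with singular conjugacy go back to Arnold \cite{A},
and Yoccoz \cite{Y2} found all rotation numbers for which the conjugacy can
fail to be analytic.

The answer in the analytic class depends on finer arithmetic than the
Liouville property. For an irrational $\tau\in(0,1)$ we put $\al_0=\tau$ and
write $1/\al_n=a_{n+1}+\al_{n+1}$, where $a_{n+1}$ is an integer and
$0<\al_{n+1}<1$. Let
$$
 L_n=\log\frac1{\al_n},\qquad S_n=L_0+\dots+L_{n-1},\qquad
 B_n=\sum_{j\ge n}e^{S_n-S_j}L_j .
$$
The set $\cB$ of {\em Brjuno numbers} is defined by $B_0<\infty$. For
$n\ge1$ and $y\ge0$ let
$$
 \rho_n(y)=\begin{cases} e^y, & y\le L_n,\\
                e^{L_n}(y-L_n+1), & y\ge L_n.\end{cases}
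$$

\begin{definition}[Yoccoz]\label{defH}
A Brjuno number belongs to $\cH$ if for every $m\ge1$ the sequence given by
$y_m=0$ and $y_{n+1}=\rho_n(y_n)$ satisfies $y_n\ge B_n$ for some $n\ge m$.
\end{definition}

Yoccoz proved that $\tau\in\cH$ if and only if every analytic diffeomorphism
with rotation number $\tau$ is analytically conjugate to the rotation
$R_\tau$. By analogy with the smooth case one might expect every $\beta$ to
occur as soon as $\tau\notin\cH$. This is false, and the correct condition
is the following one.

\begin{definition}
The class $\cH^*$ is obtained by replacing $\rho_n$ in
Definition~\ref{defH} with
$$
 \rho_n^*(y)=\max\Big\{\rho_n(y),\ \exp\frac{L_n\,y}{y+S_n}\Big\}.
$$
\end{definition}

\begin{proposition}\label{classes}
We have $\cH\subset\cH^*\subset\cB$, and both inclusions are strict:
\begin{enumerate}
\item if $a_{n+1}=\lceil e^{\sqrt{a_n}}\,\rceil$ for all large $n$, then
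      $\tau\in\cH^*\setminus\cH$;
\item if $a_{n+1}=\lceil e^{2a_n}\rceil$ for all large $n$, then
      $\tau\in\cB\setminus\cH^*$.
\end{enumerate}
\end{proposition}

Our main results are the next two theorems. Together they show that the
values $0<\beta<1$ occur precisely outside $\cH^*$. We include the endpoint
$\beta=0$ to make the list complete.

\begin{theorem}\label{main}
Let $\tau$ be irrational. Suppose that $\tau\notin\cH^*$ and $0<\beta<1$, or
that $\tau\notin\cH$ and $\beta=0$. Then there is a real-analytic circle
diffeomorphism $f$ with rotation number $\tau$ whose invariant measure $\mu$
satisfies \eqref{goal}. For $\beta>0$ the distribution function of $\mu$ is
H\"older continuous with exponent $\beta$.

If $\tau\notin\cB$, then $f$ can be chosen holomorphic and arbitrarily close
to $R_\tau$ on any given strip $|\im z|<\D$.
\end{theorem}

\begin{theorem}\label{rigid}
Let $f$ be a real-analytic circle diffeomorphism with rotation number
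$\tau\in\cH^*$ and invariant measure $\mu$. If $\ud_B\,\mu>0$, in particular
if $\dim_H\mu>0$, then $f$ is analytically conjugate to $R_\tau$.
\end{theorem}

Since $R_\tau$ itself satisfies \eqref{goal} with $\beta=1$, these results
and Yoccoz's theorem give the following classification.

\begin{corollary}
For an irrational $\tau$, the set of values of $\dim_H\mu$ over all
real-analytic circle diffeomorphisms with rotation number $\tau$ is
$$
 \{1\}\ \text{ if }\tau\in\cH,\qquad
 \{0,1\}\ \text{ if }\tau\in\cH^*\setminus\cH,\qquad
 [0,1]\ \text{ if }\tau\notin\cH^*.
$$
This is also the set of $\beta$ for which some such diffeomorphism satisfies
\eqref{goal}.
\end{corollary}

It also follows that $\cH^*$ is exactly the set of rotation numbers for
which H\"older continuity of the distribution function of $\mu$, for
analytic $f$, forces its analyticity. The last assertion of
Theorem~\ref{main} fails for every Brjuno number, by Theorem~\ref{local}
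below.

Both proofs use the renormalization of analytic circle maps by gluing and
uniformization, which is due to Yoccoz \cite{Y2}. So is the idea of
reversing it to build examples; see also \cite{PM,EFK}. Two further
ingredients lead to $\rho_n^*$. If $\mu$ has positive dimension, then each
renormalization is very close to the identity on an interval that is not too
short. A harmonic measure estimate then makes the next renormalization
analytic on an unusually wide strip. Conversely, we show that this gain is
essentially optimal by gluing along flows with a bottleneck of very high
order. The final passage from lengths of intervals to dimensions follows
\cite{S}.

\section{Preliminaries}

We write $C$ for absolute constants and $C_f$ for constants that depend on
$f$. The {\em distortion} of a diffeomorphism on an interval is the ratio of
the largest and the smallest values of its derivative there.

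\subsection{Rotation number and renormalization}\label{renorm}
(See \cite{H,EFK}.) Let $S^1=\R/\Z$ and $T(x)=x+1$. Let $f$ be an
orientation-preserving analytic diffeomorphism of $S^1$ with irrational
rotation number $\tau\in(0,1)$, and let $F$ be its lift with translation
number $\tau$. Then $F(x)>x$ and $\int(F(x)-x)\,d\mu=\tau$. The distribution
function $h$ of $\mu$ is a homeomorphism of $\R$ that fixes $0$, commutes
with $T$, and satisfies $h\circ F=h+\tau$.

Let $p_n/q_n$ be the convergents of $\tau$. We have $q_n\le e^{S_n}$ and
$\al_n\al_{n+1}<1/2$, so
\begin{equation}\label{geom}
 S_n\ge\lfloor n/2\rfloor\log2,\qquad \sum_{j\ge n}e^{S_n-S_j}\le4.
\end{equation}
Put $g_0=T$, $g_1=F$, and $g_{n+2}=g_n\,g_{n+1}^{-a_{n+1}}$. Then
$g_n=(T^{-p_{n-1}}F^{q_{n-1}})^{\pm1}$ has translation number $e^{-S_n}$,
and $g_n,g_{n+1}$ generate the same group as $T,F$. Let $I_n=[0,g_n(0)]$.
The arcs $f^j(I_n)$ with $0\le j<q_n$ have disjoint interiors. Those with
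$0\le j<2q_n$ cover $S^1$, and for these $j$ the distortion of $f^j$ on
$I_n$ is at most $C_f$.

Denjoy's inequality states that
$|\log g_n'|\le\operatorname{Var}_{S^1}\log F'$. We also use the following
estimates of Yoccoz \cite{Y1}, see \cite[Section 2.3]{EFK}. Let
$M_n=\max(g_n(x)-x)$, so that $M_n\to0$. Then for $0\le j\le q_n$,
\begin{equation}\label{real}
 \Big|\frac{(F^j)''(0)}{(F^j)'(0)}\Big|\le\frac{C_fM_n^{1/2}}{|I_n|}
 \qquad\text{and}\qquad |\log g_n'|\le C_fM_n^{1/2}.
\end{equation}

Let $\Psi$ be an increasing analytic diffeomorphism of $\R$ with $\Psi(0)=0$
and $\Psi g_n\Psi^{-1}=T$. We call $F_n=\Psi g_{n+1}\Psi^{-1}$ an
{\em $n$-th renormalization} of $F$, and we call the distortion of $\Psi$ on
$I_n$ its {\em distortion}. The map $F_n$ commutes with $T$ and has
translation number $\al_n$. Its invariant measure $\mu_n$ has distribution
function
\begin{equation}\label{hn}
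 h_n=e^{S_n}\,h\circ\Psi^{-1}.
\end{equation}
Hence $F$ is analytically linearizable if $F_n$ is. A first renormalization
of $F_n$ is an $(n+1)$-th renormalization of $F$, whose distortion is at
most the product of the two distortions.

\subsection{Analytic diffeomorphisms}
Let $U_\D=\{|\im z|<\D\}$ and
$$Q(a,b;\D)=\{z\in U_\D:\ a<\re z<b\}.$$
We denote by $\cD(\al,\D)$ the set of lifts $F$ of analytic circle
diffeomorphisms that have translation number $\al$ and extend
holomorphically to $U_\D$ with $|F(z)-z|\le4$.

If $u$ is holomorphic and $1$-periodic on $U_\D$ and $|u|\le M$, then its
Fourier coefficients satisfy $|\hat u(j)|\le Me^{-2\pi|j|\D}$. Therefore,
for real $x$, $1\le d\le\D$, and $|\im z|\le\D-d$,
\begin{equation}\label{fourier}
 |u(z)-u(x)|\le\tfrac14Me^{-d}\qquad\text{and}\qquad
 |u'(z)|\le\tfrac14Me^{-d}.
\end{equation}
In particular, for $F\in\cD(\al,\D)$ we have $|F(z)-z-\al|\le e^{-d}$ for
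these $z$, and $F$ is injective on $\{|\im z|\le\D-1\}$.

We will often use a consequence of Rouch\'e's theorem. A holomorphic map
that is $\e$-close to the identity on a domain has a holomorphic inverse
branch, also $\e$-close to the identity, defined at all points of the domain
farther than $2\e$ from its boundary. The same applies to maps close to a
translation.

The next result is Yoccoz's local linearization theorem \cite{Y2}; see also
\cite[Section 1.3]{EFK}.

\begin{theorem}\label{local}
There is an absolute constant $C_0$ such that if $\tau\in\cB$ and $F$ is
holomorphic and injective on $U_\D$ with $\D>B_0/2\pi+C_0$, then $f$ is
analytically conjugate to $R_\tau$.
\end{theorem}

\subsection{Hausdorff and box dimensions}\label{dims}
(See \cite{P} and \cite[Chapter 10]{F}.) Let $N(Z,r)$ be the least number of
arcs of length $r$ that cover a set $Z\subset S^1$. The lower and upper
limits of $\log N(Z,r)/\log(1/r)$ as $r\to0$ are denoted by $\ud_BZ$ and
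$\od_BZ$. For a probability measure $\mu$,
\begin{align*}
 \dim_H\mu&=\inf\{\dim_HZ:\ \mu(Z)=1\},\\
 \ud_B\,\mu&=\lim_{\e\to0}\,\inf\{\ud_BZ:\ \mu(Z)>1-\e\},
\end{align*}
and $\od_B\,\mu$ is defined similarly. On $S^1$ we have
$\overline d_\mu\le1$ almost everywhere, and
\begin{equation}\label{chain}
 \operatorname{ess\,sup}\underline d_\mu=\dim_H\mu\le\ud_B\,\mu
 \le\od_B\,\mu\le1.
\end{equation}

\section{Proofs}

\subsection{Proof of Proposition \ref{classes}}
We begin with arithmetic facts that are used in all the proofs. Let $m\ge1$
and $y_m\ge0$. A sequence $(y_n)_{n\ge m}$ is an {\em orbit} if
$y_{n+1}=\rho_n(y_n)$, and a {\em $*$-orbit} if $y_{n+1}=\rho_n^*(y_n)$. An
index $n$ is {\em resonant} for the sequence if $y_n\le2L_n$. The functions
$\rho_n\le\rho_n^*$ are strictly increasing and coincide on $[L_n,\infty)$.

\begin{lemma}\label{orbits}
\begin{enumerate}
\item Orbits and $*$-orbits satisfy
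\begin{gather*}
 y_n+1\le y_{n+1}\le e^{L_n}(\max\{y_n-L_n,0\}+1),\\
 y_{n+2}\ge\sqrt2\,y_n,\qquad y_ne^{-S_n}\le y_me^{-S_m}+4.
\end{gather*}
\item For every $*$-orbit there is $c>0$ such that $y_n\ge e^{cS_n}$ for all
large $n$.
\item If an orbit has infinitely many resonant indices, then $L_n/S_n$ is
unbounded along them.
\item If $\tau\notin\cH$ (respectively $\tau\notin\cH^*$), then some orbit
(respectively $*$-orbit) has infinitely many resonant indices. If
$\tau\notin\cB$, then all of them do.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\rho_n(y)=\max_{0\le t\le L_n}e^t(y-t+1)$. For the lower bounds
we take $t=0$ and $t=\frac12\log2$; the latter is allowed for at least one
of any two consecutive indices. The upper bounds follow from the definitions
and \eqref{geom}.

(2) Choose $N$ large and $0<c\le1/4$ with $\log y_N\ge cS_N$. We show that
the inequality $\log y_n\ge cS_n$ passes from $n\ge N$ to $n+1$. If $n$ is
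not resonant, then
$$\log y_{n+1}\ge L_n+\log y_n+\log(1-L_n/y_n)\ge\log y_n+L_n/2.$$
If $n$ is resonant, then $\log\rho_n(y_n)\ge y_n/2$. Since
$y_n/4\ge\log y_n\ge cS_n$, averaging the logarithms of the two terms in
$\rho_n^*$ gives
$$\log y_{n+1}\ge\frac{y_n}4+\frac{L_n}2\cdot\frac{4c}{1+4c}
 \ge cS_n+cL_n.$$

(3) Suppose that $L_n\le KS_n$ for all resonant $n$. For large resonant $n$
we have $\log y_{n+1}\ge y_n/2\ge(K+1)\log y_n$ and $S_{n+1}\le(K+1)S_n$. So
the induction in (2) again gives $y_n\ge e^{cS_n}$ for large $n$. This is
incompatible with $y_n\le2KS_n$ holding infinitely often.

(4) If there are no resonant indices from $n$ on, then
$y_j=L_j-1+\al_jy_{j+1}$ for $j\ge n$. Hence $y_n\ge B_n-4$ by \eqref{geom},
which is impossible for $\tau\notin\cB$. If $\tau$ is a Brjuno number
outside the class in question, there is a sequence with $y_m=0$ and
$y_n<B_n$ for all $n\ge m$. Let $(y_n')$ be the sequence of the same kind
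with $y'_{m+1}=0$, so that $y_n'<y_n$. If it had only finitely many resonant
indices, then for large $n$ the difference $y_n-y_n'$ would be a fixed
positive multiple of $e^{S_n}$. This contradicts $B_n-4\le y_n'<y_n<B_n$.
\end{proof}

We now prove the proposition. The inclusions follow from $\rho_n\le\rho_n^*$
and monotonicity. By \eqref{geom},
$B_n-L_n\le4\sup_{j\ge n}\al_jL_{j+1}$.

In case (1) we have $L_n\to\infty$ and $L_{n+1}\sim e^{L_n/2}$. Thus
$\tau\in\cB$ and $B_n-L_n\to0$. For large $n$ the inequality $y\le L_n/3$
implies $\rho_n(y)\le L_{n+1}/3$, so $\tau\notin\cH$. By
Lemma~\ref{orbits}(2), every $*$-orbit satisfies
$y_{n+1}\ge e^{3L_n/4}\ge B_{n+1}$ for large $n$, so $\tau\in\cH^*$.

In case (2) we have $e^{L_n}\le L_{n+1}\le3e^{L_n}$ for large $n$, so
$\tau\in\cB$. For these $n$ the inequality $y<L_n$ implies
$\rho_n^*(y)<L_{n+1}$, so $\tau\notin\cH^*$. \qed

\subsection{Proof of Theorem \ref{rigid}}
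We will show that the renormalizations of $F$ are analytic on strips whose
widths dominate a $*$-orbit. The first three lemmas are versions of the
renormalization estimates of \cite{Y2}, proved here in the form we need.

\begin{lemma}\label{glue}
There is $\e_0>0$ with the following property. Let $\D\ge20$,
$1/8\le W\le\D/10$, and $0<\e\le\e_0W/\D$. Let $G$ and $P$ be commuting
increasing analytic diffeomorphisms of $\R$ with $G(x)>x$. Suppose that they
have holomorphic extensions satisfying
\begin{align*}
 |G(z)-z-1|&\le\e\quad\ \text{ on }Q(-2W,2W;\D),\\
 |P(z)-z|&\le W\quad\text{on }Q(-W,1+W;\D).
\end{align*}
Then there is an increasing analytic diffeomorphism $\Phi$ of $\R$ such that
\begin{enumerate}
\item $\Phi(0)=0$ and $\Phi G\Phi^{-1}=T$;
\item $|\Phi'-1|\le C\e\le1/3$ on $[0,G(0)]$;
\item $\Phi P\Phi^{-1}$ extends holomorphically to $U_{\D-2W-2}$ and moves
points of this strip by at most $2W$.
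\end{enumerate}
\end{lemma}

\begin{proof}
Let $u(z)=G(z)-z-1$. Fix a smooth function $\zeta:\R\to[0,1]$ that equals
$0$ on $(-\infty,7/8]$ and $1$ on $[15/16,\infty)$. On
$Q_0=Q(-\frac1{16},\frac{17}{16};\D-1)$ we put
$$\chi(z)=z+\zeta(\re z)\,u(z-1).$$
By the Cauchy estimates $\chi$ is $C\e$-close to the identity in $C^1$. So
it is a diffeomorphism onto a domain that contains
$Q_1=Q(-\frac1{20},\frac{21}{20};\D-\frac32)$. For $|\re z|<1/16$ we have
$\chi(z)=z$ and $\chi(z+1)=G(z)$.

The Beltrami coefficient of $\chi$ is at most $C\e$ and vanishes unless
$7/8\le\re z\le15/16$. We extend it by zero for $|\im z|\ge\D-1$, and then
$1$-periodically. Let $\psi$ be the quasiconformal homeomorphism of $\C$
that has this coefficient and fixes $0$ and $1$ \cite{AB}. By uniqueness,
$\psi$ commutes with $T$ and with complex conjugation. Thus for every $z_0$
the map $z\mapsto\psi(z_0+z)-\psi(z_0)$ also fixes $0$ and $1$. It is
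therefore $C\e$-close to the identity on the unit disc. (This follows from
the Schwarz lemma, since normalized solutions depend holomorphically on the
coefficient and are uniformly bounded on the disc for coefficients of norm
at most $1/2$.)

The map $\Phi=\psi\circ\chi^{-1}$ is holomorphic and injective on $Q_1$, and
real on the real axis. It fixes $0$ and satisfies $\Phi G=T\Phi$ near $0$.
This equation extends it to an analytic diffeomorphism of $\R$, which gives
(1). The oscillation of $\Phi(z)-z$ on subsets of $Q_1$ of diameter $1/2$ is
at most $C\e$. This gives (2), and also $|\Phi(z)-z|\le C\e\D$ on $Q_1$.

We extend $\Phi$ from $Q_1$ to the right by $\Phi=T\Phi G^{-1}$ and to the
left by $\Phi=T^{-1}\Phi G$. Each step widens the rectangle by up to $1-\e$,
decreases its height by $\e$, and adds $\e$ to the bound for $|\Phi(z)-z|$.
After at most $2W+1$ steps in each direction, $\Phi$ is holomorphic on
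$$Q_2=Q(-\tfrac32W,\,1+\tfrac32W;\ \D-2-\tfrac12W),$$
and $|\Phi(z)-z|\le C\e\D\le W/10$ there if $\e_0$ is small. Then
$\Phi^{-1}$ is defined on $Q(-W/4,1+W/4;\D-2-2W)$, and $P\Phi^{-1}$ maps
this rectangle into $Q_2$. On this rectangle $\Phi P\Phi^{-1}$ moves points
by at most $2W$. Since it commutes with $T$ on $\R$, we obtain (3).
\end{proof}

\begin{lemma}\label{start}
For every $\D\ge20$ and all sufficiently large $n$, the map $F$ has an
$n$-th renormalization in $\cD(\al_n,\D)$ with distortion at most $2$.
\end{lemma}

\begin{proof}
Let $\ell=|I_n|$, $\phi_j(z)=F^j(\ell z)$, and $N_j=\phi_j''/\phi_j'$. By
\eqref{real}, $|N_j(0)|\le\eta$ for $j\le q_n$, where $\eta=C_fM_n^{1/2}$.
We claim that for large $n$ and $j\le q_n$ the map $\phi_j$ is holomorphic
on the disc $|z|<10\D$, with $\phi_j'\ne0$ and $|N_j|\le2\eta$.

Suppose that this holds for all $i<j$. Since $\eta$ is small,
$|\phi_i'|\le2|F^i(I_n)|\le2M_n$ on the disc. So $\phi_i$ takes values in a
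fixed strip where $F$ is holomorphic, $F'\ne0$, and the Schwarzian
derivative $\mathcal SF$ is bounded. Hence $\phi_j$ is defined,
$\phi_j'\neq0$, and
$$
 |N_j'-\tfrac12N_j^2|
 =\Big|\sum_{i<j}(\mathcal SF\circ\phi_i)\,(\phi_i')^2\Big|
 \le C_fM_n\sum_{i<j}|F^i(I_n)|\le C_fM_n .
$$
Along a ray from $0$ we thus have $|N_j'|\le C_f\eta^2$ as long as
$|N_j|\le2\eta$. Since $10\D C_f\eta^2<\eta$ for large $n$, the claim
follows.

We apply the claim to $j=q_{n-1}$ and $j=q_n$. Together with \eqref{real} it
shows that the maps $(\phi_{q_i}-p_i)/\ell$, $i=n-1,n$, move $0$ by at most
$2$, and that their derivatives tend to $1$ uniformly on the disc. The maps
$G(z)=g_n(\ell z)/\ell$ and $P(z)=g_{n+1}(\ell z)/\ell$ are these maps or
their inverses. So they are holomorphic on $|z|<5\D$, with derivatives
tending to $1$ uniformly. Also $G(0)=1$ and $0<P(0)<1$. We apply
Lemma~\ref{glue} with $W=2$ and height $\D+6$, and take
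$\Psi(x)=\Phi(x/\ell)$.
\end{proof}

\begin{lemma}\label{step}
There are absolute constants $\D_*$ and $c_0,\delta_0>0$ with the following
property. Let $F\in\cD(\al,\D)$, where $\al=e^{-L}\in(0,1)$ is irrational
and $\D\ge\D_*$, and let $\al'$ be the fractional part of $1/\al$. Then $F$
has a first renormalization in $\cD(\al',\D')$ with distortion at most $2$
in each of the following cases:
\begin{enumerate}
\item $L\le\D/16$ and $\D'=e^L(\D-3L-3\log\D)$;
\item $|F(z)-z|\le\delta\le\delta_0$ on $U_1$ and $\D'=c_0/\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $1/\al=a+\al'$.

(1) Let $D=(\D-3L-2\log\D)/\al$ and $G(z)=F(\al z)/\al$. By \eqref{fourier},
$|G(z)-z-1|\le\e$ on $U_D$, where $\e=(\al/\D)^2\le D^{-2}$. Since
$a\e\le\D^{-2}$, the map $P=G^{-a}+1/\al$ is holomorphic on $U_{D-1}$ and
$|P(z)-z|\le2$ there. We apply Lemma~\ref{glue} with $W=2$ and height $D-1$,
take $\Psi(x)=\Phi(x/\al)$, and note that $D-7\ge\D'$.

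(2) Let $D=c/\delta$, where $c$ is a small absolute constant and $\delta_0$
is much smaller than $c$. The map $F^{-1}$ is holomorphic on $U_{1/2}$, and
$|(\log(F^{-1})')'|\le C\delta$ there. Put $\ell=F(0)$ and
$\phi_j(z)=F^{-j}(\ell z)$ for $0\le j\le a$. The intervals $\phi_j([0,1])$
have lengths $l_j\le\delta$, and $\sum l_j\le2$.

We show by induction that $\phi_j$ is holomorphic on $|z|<2D$ with
$|\log(\phi_j'(z)/\phi_j'(0))|\le1$. If this holds for $i<j$, then
$|\phi_i'|\le e^2l_i$, so $|\phi_i(z)-\phi_i(0)|\le15Dl_i<1/2$. Hence
$\phi_j$ is defined, and
$$
 |\log(\phi_j'(z)/\phi_j'(0))|\le\sum_{i<j}C\delta\cdot15Dl_i\le30Cc\le1 .
$$
Let $G(z)=F(\ell z)/\ell$ and $P=(\phi_a+1)/\ell$. Then $G(0)=1$ and
$0<P(0)<1$, and $|P'(0)-1|\le C\delta$ by Denjoy's inequality. On $|z|<2D$
we obtain
\begin{align*}
 |G(z)-z-1|&\le C\delta D\le\e_0/10,\\
 |P(z)-z|&\le1+C(c+\delta)D\le D/10 .
\end{align*}
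We apply Lemma~\ref{glue} with $W=D/10$ and height $D$, and take
$\Psi(x)=\Phi(x/\ell)$. The resulting renormalization moves points of
$U_{D/2}$ by at most $D/5$. By \eqref{fourier} it belongs to
$\cD(\al',D/4)$.
\end{proof}

The assumption on the dimension enters only through the next lemma.

\begin{lemma}\label{key}
Let $\tau\in\cB$ and $\ud_B\,\mu>0$. There are $K$, $M$, and $n_0$,
depending only on $f$, with the following property. If $n\ge n_0$,
$\D\ge20$, and $F_n\in\cD(\al_n,\D)$ is an $n$-th renormalization of $F$
with distortion at most $2^n$, then
$$
 |F_n(z)-z|\le M\exp\Big(-\frac{L_n\,\D}{\D+KS_n}\Big)\quad\text{on }U_1.
$$
\end{lemma}

\begin{proof}
There is $0<\gamma<1$ such that for every $r<\gamma$, any union of at most
$r^{-\gamma}$ arcs of length at most $r$ has measure at most $1-\gamma$.
Indeed, otherwise we could choose such a union $Y_j$ of measure greater than
$1-\gamma$ for each $\gamma=2^{-j}$. The sets $\bigcap_{j\ge N}Y_j$ would
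have lower box dimension zero and measures tending to $1$.

Let $M=4/\gamma$, $u(z)=F_n(z)-z$, and
$X=\{x\in[0,1]:\ u(x)\le M\al_n\}$. We first show that $X$ contains an
interval that is not too short. Since $u>0$ on $\R$ and
$\int u\,d\mu_n=\al_n$, we have $\mu_n(X)\ge1-\gamma/4$. By \eqref{hn}, the
complement of
$$Y=\bigcup_{0\le j<2q_n}f^j(\Psi^{-1}X)$$
has $\mu$-measure at most $2q_ne^{-S_n}\gamma/4\le\gamma/2$.

The function $u-M\al_n$ is bounded by $2M$ on $U_\D$, and its modulus is at
least $\al_n$ at a real point where $u=\al_n$. Jensen's formula in the disc
of radius $2$ about this point shows that it has at most
$(L_n+\log2M)/\log2$ zeros on the circle. As $L_n\le B_0e^{S_n}$, the set
$X$ has at most $C_fe^{S_n}$ components. So for large $n$ their images
represent $Y$ as a union of at most $e^{3S_n}$ arcs. One of these arcs must
be longer than $r=e^{-3S_n/\gamma}$. The distortion of $f^j\Psi^{-1}$ on
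$[0,1]$ is at most $C_f2^n$. By \eqref{geom}, $X$ has a component $J$ with
$$|J|\ge r/(C_f2^n)\ge e^{-K_1S_n},$$
where $K_1$ depends only on $f$.

Now we consider the continuous function
$$V(z)=\frac1{|J|}\int_J\log|2\sin\pi(z-x)|\,dx$$
on $\C/\Z$, which is harmonic outside $J$. Since
$|\sin\pi z|\ge2\operatorname{dist}(\re z,\Z)$, we have
$V\ge\log|J|-1\ge-K_1S_n-1$ everywhere. Also $V\ge\pi\D-1$ for
$|\im z|=\D$, and $V\le4$ on $U_1$. Therefore the function
$$\log\frac{|u|}M+L_n\,\frac{\pi\D-1-V}{\pi\D+K_1S_n}$$
is subharmonic on $(U_\D/\Z)\setminus J$, is nonpositive on $J$, and has
nonpositive upper limits on $|\im z|=\D$. By the maximum principle it is
nonpositive everywhere. On $U_1$ this gives, for $S_n\ge5$,
$$
 \log\frac M{|u|}\ge L_n\,\frac{\pi\D-5}{\pi\D+K_1S_n}
 \ge\frac{L_n\,\D}{\D+(K_1+1)S_n}.
$$
So the lemma holds with $K=K_1+1$.
\end{proof}

Now let $\tau\in\cH^*$ and $\ud_B\,\mu>0$. Put $\kappa=\max\{96,2K\}$, and
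let $y_*$ be large in terms of $\kappa$ and $M$. By Lemma~\ref{start} there
is $m\ge n_0$ with $S_m\ge y_*$ such that $F$ has an $m$-th renormalization
in $\cD(\al_m,2\kappa y_*)$ with distortion at most $2$. Let $(y_n)$ be the
$*$-orbit with $y_m=y_*$, and put
$$\kappa_m=2\kappa,\qquad\kappa_{n+1}=\kappa_n(1-y_n^{-1/2}).$$
By Lemma~\ref{orbits}(1), $\kappa\le\kappa_n\le2\kappa$ for all $n$.

We claim that for every $n\ge m$ there is an $n$-th renormalization
$F_n\in\cD(\al_n,\kappa_ny_n)$ with distortion at most $2^n$. Suppose that
this holds for $n$. We write $y,L,S$ for $y_n,L_n,S_n$, and put
$\D=\kappa_ny$. It suffices to show that Lemma~\ref{step} applies with
$\D'\ge\kappa_{n+1}y_{n+1}$.

If $L\le y/2$, then $y_{n+1}=e^L(y-L+1)$. Part (1) of that lemma suffices,
since
$$
 \D-3L-3\log\D\ge\kappa_n(y-L+1)-\kappa_n-3\log\D\ge\kappa_{n+1}(y-L+1).
$$
If $y/2<L\le\D/16$, then $y_{n+1}\le e^L(y/2+1)$. Part (1) suffices again,
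since $\D-3L-3\log\D\ge3\D/4\ge\kappa_n(y/2+1)$.

Finally, let $L>\D/16\ge6y$. Then $\log y_{n+1}=\max\{y,s\}$, where
$s=Ly/(y+S)$. Let $\delta=\sup_{U_1}|F_n(z)-z|$. By \eqref{fourier},
$$\delta\le e^{-L}+e^{1-\D}\le2e^{-6y}\le\delta_0.$$
So if $s\le y$, then $\log(1/\delta)\ge\log y_{n+1}+5y-1$. If $s>y$, then
Lemma~\ref{key} and the inequality $\D\ge2Ky$ give
$$
 \log\frac M\delta\ge\frac{2Ly}{2y+S}=s+\frac{sS}{2y+S}
 \ge\log y_{n+1}+\frac{\min\{y,S\}}3 .
$$
Since $y,S\ge y_*$, in both cases $c_0/\delta\ge2\kappa y_{n+1}$, and part
(2) of Lemma~\ref{step} applies. This proves the claim.

Since $\tau\in\cH^*$ and the maps $\rho_n^*$ are increasing, $y_n\ge B_n$
for some $n$. For this $n$ we have $\kappa_ny_n-1>B_n/2\pi+C_0$. By
Theorem~\ref{local}, $F_n$ is analytically linearizable, and hence so is
$f$. \qed

\subsection{Proof of Theorem \ref{main}}
We will build the renormalizations of $f$ in reverse order. Each of them is
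obtained from the time-one map of a vector field by cutting the circle and
regluing it with the next renormalization.

In the next two lemmas $\al=e^{-L}\in(0,1)$ is irrational, $1/\al=a+\al'$ as
before, and $\D$ exceeds a large absolute constant. Let $v$ be an entire
$1$-periodic function that is positive on $\R$, and let
$t(x)=\int_0^xds/v(s)$. We call $v$ {\em admissible for} $(\al,\D,\D')$ if
$t(1)=1/\al$ and, for $W=1/8$ or for $W=2$,
\begin{itemize}
\item[(A)] $|v|\le W$ on $U_{\D+8}$;
\item[(B)] $v$ has no zeros in $Q(-2W,2W;\D+6)$, and the extension of $t$ to
this rectangle satisfies $|\im t|\le\D'-2\log\D$.
\end{itemize}

\begin{lemma}\label{inverse}
Let $v$ be admissible for $(\al,\D,\D')$. Then every
$\hat F\in\cD(\al',\D')$ is a first renormalization of some
$F\in\cD(\al,\D)$ with the following property. If $H$ and $\hat H$ are the
inverses of the distribution functions for $F$ and $\hat F$, then for every
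interval $J\subset[0,1]$,
\begin{equation}\label{lengths}
 e^{-C/\D^2}\le\frac{|H(J)|}{|t^{-1}(\hat H(J/\al))|}\le e^{C/\D^2}.
\end{equation}
\end{lemma}

\begin{proof}
The maps $G=t^{-1}T^a\hat F\,t$ and $P=t^{-1}Tt$ commute, and $G(x)>x$. Let
$\phi^s$ be the flow of $v$ in complex time. By (A), $\phi^s(z)$ is defined
and holomorphic for $z\in U_{\D+6}$ and $|s|\le1$, and
$|\phi^s(z)-z|\le W|s|$. Put $u(z)=\hat F(z)-z-\al'$. Since
$t(x+1)=t(x)+a+\al'$, we have
$$P(x)=\phi^1(x)\qquad\text{and}\qquad G(x)=1+\phi^{u(t(x))}(x).$$
By (B) and \eqref{fourier}, $|u\circ t|\le\D^{-2}$ on $Q(-2W,2W;\D+6)$. So
Lemma~\ref{glue} applies with height $\D+6$ and $\e=W\D^{-2}$.

Let $F=\Phi P\Phi^{-1}$ and $H(s)=\Phi\,t^{-1}\hat H(s/\al)$. Then $H(0)=0$,
$H(s+1)=H(s)+1$, and $H(s+\al)=F(H(s))$. Thus $F\in\cD(\al,\D)$, and $H$ is
the inverse of its distribution function. The map $\Psi=t\,\Phi^{-1}$
exhibits $\hat F$ as a first renormalization of $F$. Finally,
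\eqref{lengths} follows from Lemma~\ref{glue}(2), since
$t^{-1}\hat H([0,1/\al])=[0,G(0)]$.
\end{proof}

We use two kinds of vector fields. Those of the first kind are almost
constant on $\R$. Those of the second kind have a bottleneck of order $2k$
and width about $e^{-\theta}$.

\begin{lemma}\label{fields}
\begin{enumerate}
\item Let $0\le\lambda\le\min\{L/7,\D/2\}$ and
$\D'\ge e^L(\D-\lambda+3\log\D)$. Then there is an admissible $v$ with
$\min_\R v\ge\al(1-e^{-\D})$.
\item Let $k\ge1$ be an integer, $\theta\ge1$, and $\Lambda=L-(2k-1)\theta$.
Suppose that
\begin{equation}\label{neck}
 \Lambda\ge7k\D\qquad\text{and}\qquad\log\D'\ge\Lambda+k+2\log\D.
\end{equation}
Then there is an admissible $v$ with $\min_\R v\ge\al e^{-\theta-2}$ such
that for $0<\e<1/2$,
\begin{equation}\label{narrow}
 \big|\,t^{-1}\big([\e/\al,\,(1-\e)/\al]\big)\big|\le e^{-\theta}/\e .
\end{equation}
\end{enumerate}
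\end{lemma}

\begin{proof}
(1) If $\lambda\le1$, we take $v=\al$ and $W=2$. Otherwise $L>7$, and we
take $W=1/8$ and
$$
 v(z)=\frac{\al\,(1+b\cos2\pi z)}{\sqrt{1-b^2}},\qquad
 b=e^{-2\pi(\D+9-\lambda)}\le e^{-\D}.
$$
Then $t(1)=1/\al$. On $U_{\D+8}$ we have
$$|v|\le2\al(1+e^{2\pi(\lambda-1)})\le2e^{-7}+2e^{-2\pi}<1/8.$$
For $|\re z|\le1/4$ the real part of $\cos2\pi z$ is nonnegative, so
$|v(z)|\ge\al\max\{1,\,b\sinh2\pi|\im z|\}$. Integrating $1/v$ vertically
from the real axis, we get $|\im t|\le e^L(\D+10-\lambda)$, and (B) follows.

(2) Let $w=e^{-\theta}$, $W=1/8$, and
$$v(z)=\eta\,\big(1+(w^{-1}\cos\pi z)^{2k}\big),$$
where $\eta$ is determined by $t(1)=1/\al$. Thus
$\eta/\al=\int_0^1(\eta/v)\,dx$. The integrand is at least $1/2$ for
$|x-1/2|\le w/\pi$, and it never exceeds $\min\{1,w^2/\cos^2\pi x\}$. Hence
$$\al w/\pi\le\eta=\min{}_\R\,v\le2\al w .$$
Note that $\al w^{1-2k}=e^{-\Lambda}$. On $U_{\D+8}$ we obtain
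$|v|\le4e^{-\Lambda+2\pi k(\D+8)}\le1/8$. For $|\re z|\le1/4$ we have
$|\cos\pi z|^2\ge1/2$. Since $w^2\le1/4$, this gives
$$|v(z)|\ge\eta w^{-2k}2^{-k-1}\ge e^{-\Lambda-k}/2\pi.$$
So $|t|\le2\pi(\D+7)e^{\Lambda+k}$ on $Q(-1/4,1/4;\D+6)$, and (B) follows
from \eqref{neck}. Finally, $\al/v(x)\le\pi w/\cos^2\pi x$, so
$$\al\,t(x)\le w\tan\pi x\le\frac w{\pi(1/2-x)}\qquad\text{for }0\le x<1/2.$$
Together with the symmetry $v(1-x)=v(x)$, this implies \eqref{narrow}.
\end{proof}

\medskip\noindent{\bf The construction.}
By Lemma~\ref{orbits}(4) we can fix a sequence $(y_n)$ with infinitely many
resonant indices. It is an orbit if $\beta=0$ and a $*$-orbit if $\beta>0$.
Given numbers $K_n$, we put
$$
 \kappa_n=K_n\prod_{j\ge n}(1+y_j^{-1/2})\qquad\text{and}\qquad
 \D_n=y_n/\kappa_n .
$$
We consider only $n\ge m$, where $m$ is large, so that
$K_n\le\kappa_n\le2K_n$. Below we will choose $K_n$, and $k_n,\theta_n$ for
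resonant $n$, so that
\begin{itemize}
\item[(i)] $7\le K_n\le\frac12y_n^{1/4}$, and $K_{n+1}=K_n$ if $n$ is not
resonant;
\item[(ii)] for resonant $n$, the numbers $k_n,\theta_n$ satisfy the
assumptions of Lemma~\ref{fields}(2) for $(\al_n,\D_n,\D_{n+1})$;
\item[(iii)] along the resonant indices, $\theta_n/L_n\to0$ and
$\liminf S_n/(S_n+\theta_n)=\beta$.
\end{itemize}
We first derive the consequences of these conditions. By (i),
$\D_n\ge y_n^{3/4}$, so the numbers $\D_n$ are large and grow at least
exponentially.

For resonant $n$, let $v_n$ be given by Lemma~\ref{fields}(2). For other $n$
we use Lemma~\ref{fields}(1) with $\lambda=L_n/\kappa_n$. This is allowed,
because $L_n<y_n/2$ and
$$
 \D_{n+1}\ge e^{L_n}\,\frac{(y_n-L_n)(1+y_n^{-1/2})}{\kappa_n}
 \ge e^{L_n}\big(\D_n-\lambda+\tfrac12y_n^{1/4}\big).
$$
Thus every $v_n$ is admissible for $(\al_n,\D_n,\D_{n+1})$. Let $t_n$ be the
corresponding function $t$.

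For $N>m$ we start with the translation by $\al_N$ and apply
Lemma~\ref{inverse} with $v_{N-1},\dots,v_m$. This gives maps
$F_n^{(N)}\in\cD(\al_n,\D_n)$ for $m\le n\le N$. By Montel's theorem, along
a subsequence of $N$ they converge to a map $F_n$ for every $n$. By
\eqref{fourier} and the continuity of the translation number,
$F_n\in\cD(\al_n,\D_n)$.

Let $H_n$ be the inverse of the distribution function for $F_n$, so that
$H_n(i+j\al_n)=i+F_n^j(0)$ for integers $i,j$. The corresponding functions
for $F_n^{(N)}$ are monotone and converge to $H_n$ on this dense set, hence
everywhere. So \eqref{lengths} holds for $H_n$, $H_{n+1}$, and $t_n$.

It remains to descend from level $m$ to level $0$. The quotient of $\R$ by
$T^{a_m}F_m$ is a real-analytic circle, and so it is analytically
diffeomorphic to $S^1$. Hence there is an increasing analytic diffeomorphism
$\Phi$ fixing $0$ with $\Phi T^{a_m}F_m\Phi^{-1}=T$. As in
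Lemma~\ref{inverse}, the map $F_{m-1}=\Phi T\Phi^{-1}$ has translation
number $\al_{m-1}$ and first renormalization $F_m$. After $m$ such steps we
obtain a lift $F$ of an analytic diffeomorphism $f$ with rotation number
$\tau$.

By \eqref{hn}, the lifts of $\mu$ and $\mu_m$ to $\R$ differ by an analytic
change of variable and a constant factor. So it suffices to prove
\eqref{goal} and the H\"older property for $\mu_m$, which is the image of
the Lebesgue measure under $H_m$. From now on constants may depend on all
the choices above, but not on $n$.

\medskip\noindent{\bf Estimates for the measure.}
Let $E_n(s)$ be the fractional part of $s/\al_n$. Put
$E^{(n)}=E_{n-1}\circ\dots\circ E_m$ and $\ell_n=e^{S_m-S_n}$. We use the
following partitions of $[0,1)$, which correspond to the Ostrowski
expansion. The only {\em cylinder} of level $m$ is $[0,1)$. The cylinders of
level $n+1$ are obtained by cutting those of level $n$ at the points where
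$E^{(n)}/\al_n$ is an integer.

The map $E^{(n)}$ sends a cylinder of level $n$ affinely, with slope
$1/\ell_n$, onto $[0,1)$ or onto $[0,\al_n)$. We call the cylinder
{\em full} or {\em short} accordingly. Indeed, a full cylinder splits into
$a_{n+1}$ full ones followed by a short one, and a short cylinder becomes
full at the next level. In particular, every short cylinder lies between two
full ones on the circle. So the short cylinders have total length at most
$\al_n$, and every arc of length $3\ell_n$ contains a full cylinder.

By (A) and \eqref{fourier}, $|v_j'|\le e^{-\D_j}$ on $\R$. Since
$(\log(t_j^{-1})')'=v_j'\circ t_j^{-1}$, the distortion of $t_j^{-1}$ on any
interval $[i,i+1]$ is at most $\exp(e^{-\D_j})$. For integer $i$ this
interval is preserved by $H_{j+1}$. We now iterate \eqref{lengths}; all the
errors are summable. For each cylinder $Z$ of level $n$ we obtain a number
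$c_Z\ge\prod_{j=m}^{n-1}\min_\R v_j$ such that for all intervals
$J\subset Z$,
\begin{equation}\label{product}
 C^{-1}c_Z\,|H_n(E^{(n)}J)|\le|H_m(J)|\le C\,c_Z\,|H_n(E^{(n)}J)| .
\end{equation}

Let $\Xi_n$ be the sum of $\theta_j+2$ over the resonant indices $m\le j<n$.
Along resonant indices $L_j\ge y_j/2\to\infty$, so (iii) gives
$\Xi_n=o(S_n)$. By Lemma~\ref{fields} and \eqref{product}, a full cylinder
of level $n$ satisfies $|H_m(Z)|\ge C^{-1}\ell_ne^{-\Xi_n}$. Therefore there
is $c_1>0$ such that
\begin{equation}\label{lower}
 |H_m(J)|\ge c_1|J|\,e^{-\Xi_n}
 \quad\text{for every interval $J$ with }|J|\ge3\ell_n .
\end{equation}

Let $r_n=c_1\ell_ne^{-\Xi_n}$. By \eqref{lower}, uniformly in $x$,
$$\mu_m(B(x,r_n))\le3\ell_n=r_n^{\,1-o(1)}.$$
So the upper pointwise dimension is at least $1$ everywhere, and every set
of positive measure has upper box dimension $1$. This proves the assertions
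of \eqref{goal} about the upper dimensions.

Next we show that
\begin{equation}\label{upper}
 \ud_B\,\mu_m\le\beta .
\end{equation}
Let $n$ be large and resonant, so that
$\al_n\le e^{-y_n/2}\le\frac12n^{-2}$. Put $J_n=[n^{-2},1-n^{-2}]$. Since
$|H_{n+1}(s)-s|\le1$, it follows from \eqref{lengths} and from
\eqref{narrow} with $\e=\frac12n^{-2}$ that
$$|H_n(J_n)|\le Cn^2e^{-\theta_n}.$$
Let $Y_n$ be the union of the intervals $H_m(Z\cap(E^{(n)})^{-1}J_n)$ over
the full cylinders $Z$ of level $n$. Then $\mu_m(Y_n)\ge1-3n^{-2}$. By
\eqref{product}, the interval corresponding to $Z$ has length at most
$Cn^2e^{-\theta_n}|H_m(Z)|$. So $Y_n$ consists of at most $1/\ell_n$
intervals of total length at most $Cn^2e^{-\theta_n}$, and
$$N(Y_n,\,\ell_ne^{-\theta_n})\le Cn^2/\ell_n .$$
By (iii) and \eqref{geom}, the intersection of the sets $Y_n$ over all
resonant $n\ge N$ has lower box dimension at most $\beta$. Its measure tends
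to $1$ as $N\to\infty$, and \eqref{upper} follows.

\medskip\noindent{\bf The case of $\beta=0$.}
By Lemma~\ref{orbits}(3) there are resonant indices $m\le n_1<n_2<\dots$
with $L_{n_j}\ge4^jS_{n_j}$ and $y_{n_j}^{1/4}\ge56\cdot2^j$. We put
$$
 k_n=2^{\#\{j\,:\,n_j<n\}},\qquad K_n=28k_n,\qquad
 \theta_n=\frac{L_n-y_n/4}{2k_n-1}.
$$
Then (i) holds. For resonant $n$ we have
$$1\le L_n/(4k_n)\le\theta_n\le L_n/k_n\qquad\text{and}\qquad
 \Lambda=y_n/4\ge7k_n\D_n .$$
Since $\log y_{n+1}\ge y_n/2$ and $\kappa_{n+1}\le2y_n^{1/4}$, we also have
$$
 \log\D_{n+1}\ge y_n/2-\log(2y_n^{1/4})\ge\Lambda+k_n+2\log\D_n .
$$
This proves (ii). So far we have needed only that $y_m$ exceeds an absolute
constant. Condition (iii) holds because $k_n\to\infty$ and
$\theta_{n_j}\ge2^{j-1}S_{n_j}$. Now \eqref{upper} and \eqref{chain} show
that all the lower dimensions vanish, which proves \eqref{goal}.

\medskip\noindent{\bf The case of $0<\beta<1$.}
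By Lemma~\ref{orbits} there are constants $c,C_1>0$ such that for large $n$,
\begin{equation}\label{two}
 e^{cS_n}\le y_n\le C_1e^{S_n}.
\end{equation}
We take $m$ so that \eqref{two} holds for $n\ge m$, and so that $m$ is large
in terms of $\beta$, $c$, and $C_1$. Let $\sigma=1/\beta-1$ and
$A=14/\sigma$, and put
$$
 K_n=14(A+2),\qquad k_n=\lceil AL_n/y_n\rceil,\qquad
 \theta_n=\sigma S_n-\sqrt{S_n}.
$$
Condition (i) is clear. Condition (iii) holds because
$2L_n\ge y_n\ge e^{cS_n}$ for resonant $n$.

To check (ii) we fix a resonant $n$ and omit it from the notation. Since
$L/y\ge1/2$, we have $k\le(A+2)L/y$. Hence
$$(2k-1)\theta+7k\D\le2\sigma(A+2)\,\frac{LS}y+\frac L2\le L,$$
which is the first inequality in \eqref{neck}. Next,
$$(2k-1)\theta-k\ge k\sigma S/2\ge7LS/y\ge LS/y+3S .$$
The definition of $\rho_n^*$ gives $\log y_{n+1}\ge L-LS/y$. Therefore, by
\eqref{two},
$$\log\D_{n+1}-\Lambda-k\ge3S-\log\kappa_{n+1}\ge2\log\D,$$
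which is the second inequality in \eqref{neck}.

It remains to bound the lower dimensions from below. If $m\le j<n$ and $j$
is resonant, then $e^{cS_j}\le2L_j\le2S_n$. So $S_j=O(\log S_n)$, and by
\eqref{geom} there are $O(\log S_n)$ such indices. Hence
$\Xi_n=O(\log^2S_n)$, and
$$\Xi_{n+1}\le\Xi_n+\sigma S_n-\sqrt{S_n}+2\le\sigma S_n+C .$$
For an interval $J$ with $3\ell_{n+1}\le|J|<3\ell_n$, estimate \eqref{lower}
now gives
$$|H_m(J)|\ge c_1e^{-C}|J|\,e^{-\sigma S_n}\ge c_2|J|^{1/\beta},$$
where $c_2>0$ does not depend on $J$. Thus the distribution function
$H_m^{-1}$ is H\"older continuous with exponent $\beta$, and the lower
pointwise dimension is at least $\beta$ everywhere. Together with
\eqref{upper} and \eqref{chain}, this proves \eqref{goal}.

\medskip\noindent{\bf Examples close to the rotation.}
Let $\tau\notin\cB$. Take a large $D_0$ and put
$D_{n+1}=e^{L_n}(D_n+3\log D_n)$. Then $D_n\ge D_0e^{S_n}$, so the product
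$\prod(1+3D_n^{-1}\log D_n)$ converges. Hence $D_n\le C_2e^{S_n}$, where
$C_2$ depends on $D_0$ but not on $n$.

Let $K=28$ if $\beta=0$, and $K=14(A+2)$ if $\beta>0$. We carry out the
construction with the orbit or $*$-orbit that starts at
$y_m=2KC_2e^{S_m}$. It has infinitely many resonant indices by
Lemma~\ref{orbits}(4). By Lemma~\ref{orbits}(1), it is at most
$(2KC_2+4)e^{S_n}$, and it dominates the sequence of the same kind that
starts at $y_1=0$. So for $\beta>0$ and large $m$ it satisfies \eqref{two}
for all $n\ge m$, with constants independent of $m$.

In both cases, therefore, the construction works from level $m$ on if $m$ is
large enough, and it gives $\D_m\ge D_m$. We descend from level $m$ to level
$0$ using Lemma~\ref{inverse} and Lemma~\ref{fields}(1) with $\lambda=0$.
This produces $F\in\cD(\tau,D_0)$. By \eqref{fourier},
$|F(z)-z-\tau|\le e^{-D_0/2}$ on $U_{D_0/2}$. Since $D_0$ is arbitrarily
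large, the last assertion of Theorem~\ref{main} follows. \qed

\end{document}
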